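\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Weierstrass-type functions with real base]{On the dimension of the graphs of Weierstrass-type functions with real base and finitely smooth generator}
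\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$, where $b>1$ is any real number and $1/b<\lambda<1$. We prove that for every periodic $C^2$ function $\phi$, either $W$ is $C^2$ or its graph has Hausdorff dimension $D=2+\log\lambda/\log b$. This was known when $b$ is an integer or $\phi$ is real analytic. The same dichotomy holds for quasi-periodic $\phi$ of class $C^r$, $r>2$. There the exponent $2$ is sharp: for every $r<2$ we construct a quasi-periodic $\phi$ of class $C^r$ for which the graph has box dimension $D$ and strictly smaller Hausdorff dimension.
\end{abstract}
\maketitle

\section{Introduction and statements}

We consider the Weierstrass-type functions
\[
W(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx),
\]
where $b>1$, $1/b<\lambda<1$ and the generator $\phi:\R\to\R$ is bounded and Lipschitz. Put
\[
\alpha=-\frac{\log\lambda}{\log b},\qquad D=2-\alpha .
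\]
We write $\graph W$ for the graph over $[0,1]$ and $\mu$ for the lift of the Lebesgue measure to it. The notation $\dim\mu=D$ means that the local dimension of $\mu$ exists and equals $D$ almost everywhere. Since $W$ is $\alpha$-H\"older, this implies that the Hausdorff dimension $\dim_H$ and the box dimension $\dim_B$ of the graph both equal $D$.

By the work of Kaplan, Mallet-Paret and Yorke \cite{KMY} and of Hu and Lau \cite{HL}, for periodic or almost periodic $\phi$ the box dimension is $D$ unless $W$ is Lipschitz. The problem is whether the Hausdorff dimension obeys the same dichotomy.

Most results concern integer $b$. Building on Ledrappier \cite{Led}, Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} proved $\dim\mu=D$ for typical periodic $C^3$ generators, and for $\phi(x)=\cos2\pi x$ with $\lambda$ close to $1$. Shen \cite{Sh} treated the cosine for all $\lambda$, and B\'ar\'any, Hochman and Rapaport \cite{BHR} treated the Takagi function. Ren and Shen \cite{RS} proved the dichotomy for all real analytic periodic $\phi$. Li, Pan, Tong and Xu \cite[Theorem~F]{LPTX} have recently extended it to periodic $C^r$ generators, $r>1$.

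For arbitrary real $b$, Liu \cite{L1} has proved the dichotomy for real analytic periodic $\phi$, and in \cite{L2} has shown that the Assouad dimension then has the same value. Thus \cite{LPTX} requires an integer base and \cite{L1} an analytic generator. Our first result requires neither.

\begin{theoremA}
Let $b>1$ be real, $\lambda\in(1/b,1)$, and let $\phi$ be a $\Z$-periodic $C^2$ function. Then either $W$ is $C^2$, or $\dim\mu=D$ and
\[
\dim_H\graph W=\dim_B\graph W=D.
\]
\end{theoremA}

\begin{cor*}
For given $b$ and non-constant $\phi$, the second case holds for all but finitely many $\lambda$. It holds for every $\lambda$ if none of $b,b^2,\ldots$ is rational.
\end{cor*}

The proof applies to a wider class of generators, in which we can locate the smoothness that is needed.

\begin{definition}
A function $\phi$ is \emph{quasi-periodic of class $C^r$} if $\phi(x)=\Phi(x\omega)$, where $\Phi$ is a $C^r$ function on a torus $\T^k=\R^k/\Z^k$ and the coordinates of $\omega\in\R^k$ are linearly independent over $\Q$.
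\end{definition}

\begin{theoremB}
The conclusion of Theorem~{\rm A} holds for every real $b>1$, every $\lambda\in(1/b,1)$ and every quasi-periodic $\phi$ of class $C^r$ with $r>2$.
\end{theoremB}

\begin{theoremC}
For every $\alpha\in(0,1)$ and $1\le r<2-\alpha$ there are a quadratic irrational $b>1$ and a quasi-periodic $\phi$ of class $C^r$, with $k=2$, such that for $\lambda=b^{-\alpha}$,
\[
\dim_H\graph W<\dim_B\graph W=D.
\]
The same inequality holds for some almost periodic $\phi$ that extends to an entire function.
\end{theoremC}

Letting $\alpha\to0$, we see that Theorem~B fails for every $r<2$. Theorem~C also shows that the dichotomy of \cite{HL} does not hold for the Hausdorff dimension in its original generality, and that periodicity in \cite{L1} cannot be weakened to almost periodicity. We do not settle the case of periodic generators that are only Lipschitz, or $C^r$ with $r<2$. By Theorem~C, a proof for all $b$ would have to use periodicity in an essential way.

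As in \cite{BHR,RS}, we use Hochman's inverse theorem \cite{H}. The compact group and the two-sided series of Section~\ref{sec:series} appear, for periodic $\phi$, in \cite{L1,L2}. We replace the separation estimates that come from analyticity by a projection argument in the style of Kaufman \cite{Ka}, whose parameter is a small translation of the group. If $b$ has a sufficiently small conjugate, complex or $p$-adic, we translate in the corresponding direction. Otherwise we translate along the real line. Two derivatives are exactly what makes these two methods meet.

\section{Two-sided series and graphs of functions}\label{sec:series}

Let $\phi(x)=\Phi(x\omega)$ with $\Phi\in C^2(\T^k)$; the periodic case is $k=1$. Put $\gamma=1/(b\lambda)$ and $e(t)=e^{2\pi\ii t}$. On $\T^k$, the symbol $|\cdot|$ denotes the distance to $0$. Positive constants $c,C$ may change from line to line.

Let $\Lambda\subset\R$ be the group generated by the coordinates of $\omega$, and $M=\sum_{l\in\Z}b^l\Lambda$. We index the Fourier coefficients $\hat\phi(\xi)$ by $\xi\in\Lambda$, and set $\hat\phi=0$ off $\Lambda$. For $\xi\ne0$ let
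\[
\cc(\xi)=\sum_{l\in\Z}\lambda^l\hat\phi(b^{-l}\xi).
\]
The series converges because $\hat\phi(\xi)=O(\min(1,1/|\xi|))$, and $\cc(b\xi)=\lambda\cc(\xi)$.

Let $G=\operatorname{Hom}(M,\R/\Z)$, a compact group with Haar measure $d\theta$. An element $\theta$ has coordinates $\theta_l=(\theta(b^l\omega_1),\ldots,\theta(b^l\omega_k))\in\T^k$, and $S\theta(\xi)=\theta(b\xi)$ defines an automorphism. We identify $x\in\R$ with $\xi\mapsto x\xi$, which maps $\R$ onto a dense subgroup of $G$. Define
\[
f_\theta(t)=\sum_{l\in\Z}\lambda^l\bigl(\Phi(\theta_l+b^lt\omega)-\Phi(\theta_l)\bigr).
\]
This function is continuous in $(\theta,t)$ and uniformly $\alpha$-H\"older in $t$, and $f_0-W$ is Lipschitz. Moreover,
\begin{equation}\label{scale}
f_\theta(x+b^{-n}t)=f_\theta(x)+\lambda^nf_{S^n(\theta+x)}(t),
\end{equation}
and the Fourier series of $\theta\mapsto f_\theta(t)$ is
\begin{equation}\label{four}
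\sum_{\xi\in M\setminus\{0\}}\cc(\xi)\,(e(\xi t)-1)\,e(\theta(\xi)).
\end{equation}
Since $\nabla\Phi$ is Lipschitz, for $g\in G$ we have
\begin{equation}\label{lip}
\sup_{|t|\le1}|f_{\theta+g}(t)-f_\theta(t)|\le C\Delta(g),\qquad\text{where}\quad\Delta(g)=\sum_{l\in\Z}\min(\lambda^l,\gamma^{-l})\,|g_l|.
\end{equation}

Below, $\K$ stands for $\R$, $\mathbb C$ or a non-archimedean local field.

\begin{lemma}\label{cocycle}
Suppose a continuous homomorphism maps $\K$ onto a dense subgroup of $G$. Let $Q:G\times\K\to\R$ be continuous and not identically zero, with
\[
Q(\theta,\sigma+\sigma')=Q(\theta,\sigma)+Q(\theta+\sigma,\sigma').
\]
Then there are $R,c>0$ such that $\osc_{|\sigma|\le R}Q(\theta,\sigma)\ge c$ for all $\theta$. The constants can be chosen uniformly over a compact family of such functions $Q$.
\end{lemma}
\begin{proof}
For some $\sigma_0$ and $c$, the open set $\{\theta:|Q(\theta,\sigma_0)|>2c\}$ is non-empty. Finitely many of its translates by $\K$ cover $G$. This gives the assertion for $Q$ and for all functions close to $Q$.
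\end{proof}

\begin{lemma}\label{box}
If $\cc\equiv0$, then $W$ is $C^2$. Otherwise $\dim_B\graph W=D$.
\end{lemma}
\begin{proof}
If $\cc\equiv0$, then $f_0=0$ by \eqref{four}, so $W(x)=W(0)-\sum_{l<0}\lambda^l(\phi(b^lx)-\phi(0))$. Otherwise Lemma~\ref{cocycle} and \eqref{scale} give $\osc_If_0\asymp|I|^\alpha$ for all intervals $I$.
\end{proof}

Formulas \eqref{scale}, \eqref{four} and the second assertion of the lemma use only that $\Phi$ is continuous and $\phi$ is Lipschitz. We will need this in Section~\ref{sec:C}.

Until then we assume $\cc\not\equiv0$. We may also assume that
\begin{equation}\label{gen}
M\text{ is generated by }\{\xi:\cc(\xi)\ne0\}.
\end{equation}
Indeed, let $M'$ be the group generated by this set, and delete the Fourier modes of $\phi$ outside $M'$. This averages $\Phi$ over a closed subgroup of $\T^k$, so it preserves smoothness and does not increase $k$. Since $bM'=M'$, it changes neither $\cc$ nor $f_0$, and the new group $M$ is $M'$.

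Entropy $H$ is computed with logarithms to base $b$. Let $[y]_\delta$ be the dyadic interval containing $y$ whose length is in $(\delta/2,\delta]$. For $x$ uniformly distributed on $[0,1]$, let $\mu_\theta$ be the law of $f_\theta(x)$, and put
\[
X_n=[x]_{b^{-n}},\qquad Y_n=Y_n^\theta=[f_\theta(x)]_{\lambda^n},\qquad h_n=\int H(Y_n^\theta)\,d\theta .
\]
Changing a random variable by $O(\delta)$ changes its entropy at scale $\delta$ by $O(1)$. We use this without comment.

Let $t$ be uniform on $[0,1]$ and independent of $x$. The laws of $x$ and $x+b^{-n}t$ are $b^{-n}$-close in total variation. Hence, if $n\ge m$ and $Z$ is a function of $x$ on whose fibres $f_\theta$ has oscillation $O(\lambda^n)$, then
\begin{equation}\label{cond}
H(Y_{n+m}\mid Y_n)\ge H\bigl([f_\theta(x+b^{-n}t)]_{\lambda^{n+m}}\bigm|Z\bigr)-O(1).
\end{equation}

\begin{lemma}\label{h}
The limit $h=\lim h_n/n\le\alpha$ exists. Uniformly in $\theta$, we have $H(Y_n^\theta)\ge hn-o(n)$ and
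\[
H(Y_{n+m}^\theta\mid Y_n^\theta)\ge h_m-O(1)\qquad\text{for }n\ge n_0(m).
\]
\end{lemma}
\begin{proof}
For $Z=x$, the right side of \eqref{cond} is $\int_0^1H(Y_m^{S^n(\theta+x)})\,dx-O(1)$ by \eqref{scale}. Testing with characters shows that the law of $S^n(\theta+x)$ tends to the Haar measure, uniformly in $\theta$. The function $\theta\mapsto H(Y_m^\theta)$ is within $O(1)$ of a continuous function, so the displayed inequality follows. Summing it gives $\liminf_n\inf_\theta H(Y_n^\theta)/n\ge(h_m-O(1))/m$ for every $m$, which implies the other assertions.
\end{proof}

The next proof is a variant of the method of local entropy averages \cite{HS}.

\begin{prop}\label{dim}
If $h=\alpha$, then $\dim\mu=D$.
\end{prop}
\begin{proof}
A bi-Lipschitz shear allows us to replace $W$ by $f_0$. Fix $\eps>0$. Call $\theta$ \emph{good} if $\{t\in[-1,1]:f_\theta(t)\in E\}$ has length at most $\eps$ whenever $E$ is a union of at most $\lambda^{-(1-\eps)m}$ intervals of length $\lambda^m$. If $\theta$ is not in the interior of the good set, then $H(Y_m^\theta)$ or $H(Y_m^{\theta-1})$ is at most $(1-\eps^2/2)\alpha m+O(1)$. As $h=\alpha$, we can fix a large $m$ for which this interior has measure greater than $1-\eps$. By Weyl's metric theorem, $(S^jx)_{j\in m\mathbb N}$ is equidistributed in $G$ for almost every $x$.

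Let $N=\lceil n/\alpha\rceil$, and consider the multiples $j$ of $m$ in $[n,N-m]$. Call $j$ \emph{heavy} at $x$ if the conditional probability of $Y_{j+m}(x)$ given $X_n(x)$ and $Y_j(x)$ exceeds $\lambda^{(1-2\eps)m}$. On an interval $X_j$ there are $O(1)$ values of $Y_j$, hence $O(\lambda^{-(1-2\eps)m})$ heavy values of $Y_{j+m}$.

Let $B_j$ be the event that $X_j$ contains a point $x'$ with $S^jx'$ good, and $X_{j+m}$ contains a point at which $j$ is heavy. It is determined by $X_{j+m}$, and by \eqref{scale} its probability given $X_j$ is at most $2\eps$. By the Azuma inequality and the Borel--Cantelli lemma, for almost every $x$ and all large $n$, at most $3\eps N/m$ of the events $B_j$ occur. Together with equidistribution, this shows that at most $5\eps N/m$ indices are heavy at $x$. Therefore
\[
\mu\bigl(X_n(x)\times Y_N(x)\bigr)\le b^{-n}\lambda^{(1-C\eps)(N-n)}\le b^{-n(D-C\eps)}.
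\]
These dyadic rectangles have both sides comparable to $b^{-n}$. Thus the lower local dimension of $\mu$ is at least $D$ almost everywhere. The upper local dimension is almost everywhere at most $\dim_B\graph W=D$.
\end{proof}

\section{Hochman's inverse theorem and a criterion for full entropy}

We use the following consequence of \cite[Theorem~2.7]{H}. Here $\mathcal D_i$ is the partition into dyadic intervals of length $2^{-i}$, and $\mathsf H$ is entropy to base $2$.

\begin{theorem}[Hochman]\label{hoch}
For every $\eps>0$ and $\ell\in\mathbb N$ there is $\delta>0$ such that the following holds for large $N$. If $\nu_1,\nu_2$ are probability measures on $[0,1]$ and $\mathsf H(\nu_1*\nu_2,\mathcal D_N)<\mathsf H(\nu_1,\mathcal D_N)+\delta N$, then all but $\eps N$ indices $i\le N$ satisfy
\[
\mathsf H(\nu_1,\mathcal D_{i+\ell}\mid\mathcal D_i)>(1-2\eps)\ell\qquad\text{or}\qquad\mathsf H(\nu_2,\mathcal D_{i+\ell}\mid\mathcal D_i)<2\eps\ell .
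\]
\end{theorem}

Write $H_m(\nu)$ for the entropy of $\nu$ at scale $\lambda^m$. By Lemma~\ref{h} and concavity,
\begin{equation}\label{triv}
H_m(\mu_\theta*\nu)\ge hm-o(m)
\end{equation}
uniformly in $\theta$ and $\nu$.

\begin{lemma}\label{grow}
Suppose $h<\alpha$. For all $c,C>0$ there is $\delta>0$ such that the following holds for large $m$ and all $\theta$. If $\nu$ is supported on an interval of length $C$ and $H_m(\nu)\ge cm$, then $H_m(\mu_\theta*\nu)\ge(h+\delta)m$.
\end{lemma}
\begin{proof}
After translations and a fixed dyadic rescaling, both measures live on $[0,1]$. Put $s=h/\alpha<1$, let $2^{-N}\asymp\lambda^m$, and take a small $\eps$. By Lemma~\ref{h}, there is $\ell$ such that $\mathsf H(\mu_\theta,\mathcal D_{i+\ell}\mid\mathcal D_i)\ge(s-\eps)\ell$ for all $\theta$ and all large $i$.

Suppose the conclusion fails for a sufficiently small $\delta$. Then Lemma~\ref{h} shows that Theorem~\ref{hoch} applies to $\mu_\theta$ and $\nu$, and we also have $\mathsf H(\mu_\theta,\mathcal D_N)\le(s+\eps)N$. For any measure,
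\[
\mathsf H(\cdot,\mathcal D_N)=\frac1\ell\sum_{i\le N}\mathsf H(\cdot,\mathcal D_{i+\ell}\mid\mathcal D_i)+O(\ell).
\]
Hence the first alternative of Theorem~\ref{hoch} holds for only $O(\eps N)$ indices. It follows that $\mathsf H(\nu,\mathcal D_N)=O(\eps N)$, which is a contradiction for small $\eps$.
\end{proof}

In the criterion below, $Z$ records the height of a point to precision $\lambda^n$ and the shape of the graph near it. We ask for a random translation $v$ that keeps the heights in a fibre of $Z$ together at scale $\lambda^n$ and separates them at scale $\lambda^{n+m}$.

\begin{prop}\label{crit}
Suppose that for all large $m$ and all integers $n\in[m^4,2m^4)$ we are given:
\begin{itemize}
\item finite-valued functions $Z,A$ of $x\in[0,1]$, where $Z$ may also depend on $\theta$;
\item a reflexive symmetric relation of being \emph{neighbours} on the values of $A$;
\item a random element $v\in G$ independent of $(\theta,x)$, and an event $\Omega$ depending on $(\theta,x,v)$ whose probability tends to $1$ as $m\to\infty$, uniformly in $n$.
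\end{itemize}
Suppose that the following hold with constants independent of $m$ and $n$.
\begin{enumerate}
\item[(a)] If $Z(x)=Z(x')$, then $\Delta(S^n(x'-x))\le C\lambda^m$, and $|f_{\theta+v}(x')-f_{\theta+v}(x)|\le C\lambda^n$ for all $v$.
\item[(b)] On each fibre of $Z$ the function $A$ takes at most $b^{Cm}$ values, and each value has at most $C$ neighbours. The average of $H(A\mid Z)$ over $n$ and $\theta$ is at least $cm$.
\item[(c)] If $Z(x)=Z(x')$ and $A(x),A(x')$ are not neighbours, then
\[
\mathbb P_v\bigl((\theta,x,v)\in\Omega,\ |f_{\theta+v}(x')-f_{\theta+v}(x)|\le\lambda^{n+m}\bigr)\le b^{-cm}.
\]
\end{enumerate}
Then $h=\alpha$.
\end{prop}
\begin{proof}
Choose $n$ uniformly at random as well. By (b), with probability at least $c/(3C)$ the value $A(x)$ has conditional mass at most $b^{-cm/2}$ given $Z$. The values that have a neighbour more than $b^{cm/4}$ times heavier than themselves have total mass at most $Cb^{-cm/4}$. So, with probability bounded below, the neighbours of $A(x)$ have total conditional mass at most $Cb^{-cm/4}$.

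Let $x'$ be a conditionally independent copy of $x$ given $Z$. Integrate (c) over $x'$ and apply the Markov inequality. We find $c_1>0$ such that, with probability at least $c_1$, the value $Y_{n+m}^{\theta+v}(x)$ has conditional mass at most $b^{-c_1m}$ given $Z$. Let $\nu_Z$ be the conditional law of $\lambda^{-n}f_{\theta+v}(x)$ given $Z$. Then $H_m(\nu_Z)\ge c_2m$ with probability at least $c_2$, for some $c_2>0$.

By (a), $\nu_Z$ is supported on an interval of length $C$. By (a), \eqref{scale} and \eqref{lip}, on each fibre of $Z$ there is $\theta_Z\in G$ such that
\[
\lambda^{-n}f_{\theta+v}(x+b^{-n}t)=\lambda^{-n}f_{\theta+v}(x)+f_{\theta_Z}(t)+O(\lambda^m).
\]
Since $\theta+v$ is Haar distributed, \eqref{cond} gives
\[
\mathbb E(h_{n+m}-h_n)\ge\mathbb E\,H_m(\mu_{\theta_Z}*\nu_Z)-O(1).
\]
The left side telescopes to $hm+o(m)$. If $h<\alpha$, then by \eqref{triv} and Lemma~\ref{grow} the right side is at least $(h+c_2\delta)m-o(m)$. This is a contradiction.
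\end{proof}

\section{Proof of Theorems {\rm A} and {\rm B}}

By Lemma~\ref{box} and Proposition~\ref{dim}, it suffices to verify the hypotheses of Proposition~\ref{crit}. Throughout the section $q=\lfloor\alpha m/4\rfloor$, so that $b^q\le\lambda^{-m/4}$. Condition (c) will mostly come from the following lemma.

\begin{lemma}\label{por}
Let $\rho,\kappa\in(0,1)$, and let $w_0,w_1,\ldots>0$ satisfy $w_{p+l}\le C\kappa^lw_p$. Suppose $F:\K\to\R$ has oscillation between $w_p/C$ and $Cw_p$ on every ball of radius $\rho^p$, for all $p\ge0$. Then for all $y$ and $p$, the set $\{|\sigma|\le1:|F(\sigma)-y|\le w_p\}$ has Haar measure at most $C'b^{-c'p}$. The constants $c',C'>0$ depend only on $\K,\rho,\kappa,C,b$.
\end{lemma}
\begin{proof}
Fix a large constant $L$ and let $l\le p-L$. Every ball of radius $\rho^l$ contains a point where $|F-y|\ge w_l/(3C)$. The ball of radius $\rho^{l+L}$ about this point misses the set. Thus the set is uniformly porous between the scales $\rho^{p-L}$ and $1$. Subdivide repeatedly into a fixed large number of equal cubes, or cosets in the non-archimedean case. Each of the first $cp-O(1)$ subdivisions discards a fixed proportion of the measure.
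\end{proof}

We distinguish three cases.
\begin{enumerate}
\item[1.] Either $1/b$ is not an algebraic integer, or $b$ has a conjugate of modulus less than $\gamma$.
\item[2.] $1/b$ is an algebraic integer, and the least modulus of a conjugate of $b$ equals $\gamma$.
\item[3.] $1/b$ is an algebraic integer, and all conjugates of $b$ have modulus greater than $\gamma$.
\end{enumerate}
Only in Case 2 do we use that $\phi$ is periodic or that $r>2$.

\subsection*{The construction in Cases 1 and 2}
There is a field embedding $\Q(b)\to\K$, $b\mapsto\beta$, with $|\beta|<\gamma$ in Case 1 and $|\beta|=\gamma$ in Case 2. If $b$ is transcendental, take $\K=\mathbb C$ and a small transcendental $\beta$. If $b$ is algebraic and $1/b$ is not integral, complete $\Q(b)$ at a finite place where $|b|<1$, and raise the absolute value to a large power. In the remaining situations take $\K=\mathbb C$ and a conjugate of least modulus.

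The field $\K$ has infinite dimension over $\Q(\beta)$. Hence there is an injective additive map $\iota:M\to\K$ with $\iota(b\xi)=\beta\iota(\xi)$. Fix a non-trivial continuous character $\chi:\K\to\R/\Z$, taking $\chi=\re$ for $\K=\mathbb C$. Identify $\sigma\in\K$ with the element $\xi\mapsto\chi(\sigma\iota(\xi))$ of $G$. The image of $\K$ is dense because $\iota$ is injective. Also
\[
S\sigma=\beta\sigma,\qquad|\sigma_l|\le C|\sigma||\beta|^l,
\]
where in the non-archimedean case we use that $\chi$ vanishes near $0$. In particular,
\begin{equation}\label{small}
\Delta(\sigma)\le Cj\gamma^j\qquad\text{for }|\sigma|\le|\beta|^j,\ j\ge1.
\end{equation}

Let $\Gamma(x)$ record the points $b^lx\omega\in\T^k$, $|l-n|\le Cm$, to precision $\lambda^m$. It takes $b^{O(m^2)}$ values. If $C$ is large, then $\Gamma(x)=\Gamma(x')$ implies $\Delta(S^n(x'-x))=O(\lambda^m)$. We have
\[
H(X_n\mid Y_n^\theta,\Gamma)\ge(1-\alpha)n-O(m^2).
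\]
By the chain rule there is $i=i(n)\ge0$ with $n-i\ge(1-\alpha)n/3$ and
\[
\int H(X_{i+q}\mid X_i,Y_n^\theta,\Gamma)\,d\theta\ge(1-\alpha)q/3.
\]
Put $Z=(X_i,Y_n^\theta,\Gamma)$ and $A=X_{i+q}$. Call two values of $A$ neighbours if their distance is at most $b^{-i-q}$. Then (b) holds.

Choose $j\asymp m^4$ with $j\gamma^j\asymp\lambda^{n-i}$. We take $v=\beta^{-i}\sigma$ for a random $\sigma$ with $|\sigma|\le|\beta|^j$, specified below. If $Z(x)=Z(x')$, then by \eqref{scale},
\[
f_{\theta+v}(x')-f_{\theta+v}(x)=\lambda^if_{\vartheta+\sigma}(\tau),\qquad\vartheta=S^i(\theta+x),\quad\tau=b^i(x'-x)\in[-1,1].
\]
So (a) follows from \eqref{lip} and \eqref{small}. If $A(x)$ and $A(x')$ are not neighbours, then $|\tau|\ge b^{-q}$. For large $m$, the inequality in (c) then implies
\begin{equation}\label{coll}
|f_{\vartheta+\sigma}(\tau)|\le|\tau|\gamma^j\lambda^{m/2}.
\end{equation}
It remains to bound the probability of \eqref{coll}.

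\subsection*{Case 1}
Let $\sigma$ be uniform on the ball $|\sigma|\le|\beta|^j$, and let $\Omega$ be the whole space. Put $\psi=\omega\cdot\nabla\Phi$. For every $\vartheta\in G$ and $\sigma\in\K$,
\begin{equation}\label{exp}
f_{\vartheta+\sigma}(\tau)-f_\vartheta(\tau)=\int_0^\tau\sum_{l<0}\gamma^{-l}\bigl(\psi(\vartheta_l+\sigma_l+b^lu\omega)-\psi(\vartheta_l+b^lu\omega)\bigr)\,du+O(|\sigma|).
\end{equation}
Define
\[
Q(\vartheta,\sigma)=\sum_{l\in\Z}\gamma^{-l}\bigl(\psi(\vartheta_l+\sigma_l)-\psi(\vartheta_l)\bigr).
\]
For bounded $\sigma$ the terms are $O(\gamma^{-l}\min(1,|\beta|^l))$, which is summable since $|\beta|<\gamma$. Replace $\sigma$ by $\beta^p\sigma$ in \eqref{exp} and shift the index. Dominated convergence gives
\[
f_{\vartheta+\beta^p\sigma}(\tau)-f_\vartheta(\tau)=\tau\gamma^p\bigl(Q(S^{-p}\vartheta,\sigma)+o(1)\bigr)\qquad\text{as }m\to\infty,
\]
uniformly in $\vartheta$, $p\ge j$, $b^{-q}\le|\tau|\le1$ and bounded $\sigma$. Here we used $(|\beta|/\gamma)^jb^q\to0$.

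The Fourier coefficient of $Q(\cdot,\sigma)$ at $\xi$ is $2\pi\ii\,\xi\,\cc(\xi)(e(\sigma(\xi))-1)$, so $Q\not\equiv0$. By Lemma~\ref{cocycle}, the function $\sigma\mapsto f_{\vartheta+\sigma}(\tau)$ has oscillation comparable to $|\tau|\gamma^p$ on every ball of radius $|\beta|^p$, $p\ge j$. Lemma~\ref{por}, applied after rescaling by $\beta^j$, shows that \eqref{coll} has probability at most $b^{-cm}$. This proves (c).

\subsection*{Case 2}
Now the series defining $Q$ need not converge. Instead, the derivative in $\sigma$ behaves like a random walk and is usually large. Write $\beta=\gamma\zeta$, where $|\zeta|=1$, and let
\[
\Psi=D^2\Phi(\omega,\iota(\omega)),\qquad\text{so that}\quad\hat\Psi(\xi)=-4\pi^2\xi\,\iota(\xi)\,\hat\phi(\xi).
\]
For a function $P$ on $\T^k$ with mean zero, put
\[
\Sigma_jP(\vartheta)=\sum_{l=-j}^{-1}\zeta^lP(\vartheta_l),\qquad\|P\|_*^2=\sum_{\mathcal O}\Bigl(\sum_{\xi\in\mathcal O}|\hat P(\xi)|\Bigr)^2,
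\]
where $\mathcal O$ runs over the orbits $b^\Z\xi$, $\xi\ne0$. Young's inequality on each orbit gives $\|\Sigma_jP\|_2\le\sqrt j\,\|P\|_*$.

We claim that $\|\Psi\|_*<\infty$. No power $b^{-l}$, $l\ge1$, is rational, since it is an algebraic integer in $(0,1)$. So in the periodic case each orbit meets $\Lambda$ at most once, and $\|\Psi\|_*=\|\Psi\|_2$.

In Theorem~B, the function $\Psi$ is H\"older, so it lies in a Sobolev space of positive order. Suppose $\xi\ne0$ and $b^l\xi$ both lie in the ball of radius $R\ge2$ in $\Lambda\cong\Z^k$. Comparing their coordinates in a fixed basis over $\Q(b)$ shows that $b^l$ has logarithmic height $O(\log R)$. Hence each orbit has $O(\log R)$ points in this ball, and the claim follows from the Cauchy--Schwarz inequality.

Thus $\Psi$ is a limit of trigonometric polynomials in the norm $\|\cdot\|_*$. For such a polynomial, $\|\Sigma_jP\|_2^2/j$ tends to $\sum_{\mathcal O}|\sum_l\zeta^l\hat P(b^{-l}\xi)|^2$, where $\xi$ is any point of $\mathcal O$. Since
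\[
\sum_l\zeta^l\hat\Psi(b^{-l}\xi)=-4\pi^2\xi\,\iota(\xi)\,\cc(\xi),
\]
we get $\|\Sigma_j\Psi\|_2^2\ge cj$ for large $j$. Choose $z\in\{1,\ii\}$, depending on $j$, so that $R_j=\re(z\Sigma_j\Psi)$ has variance at least $cj/2$. For real $|s|\le\gamma^j$ and $b^{-q}\le|\tau|\le1$,
\begin{equation}\label{walk}
f_{\vartheta+sz}(\tau)-f_\vartheta(\tau)=\int_0^s\!\!\int_0^\tau R_j(\vartheta+s'z+u)\,du\,ds'+O(m|\tau s|)+O(|\tau|\gamma^{j+m}).
\end{equation}
Here $s'z$ acts as an element of $\K$ and $u$ as an element of $\R$. Indeed, the terms $-j\le l<0$ give the integral. Each other term with $-j-m\le l\le m$ is $O(|\tau s|)$. The terms with $l>m$ sum to $O(b^{-m}|s|)$, and those with $l<-j-m$ sum to $O(|\tau|\gamma^{j+m})$.

Fix a small $\delta>0$ and a trigonometric polynomial $P$ with $\|\Psi-P\|_*\le\delta^2$. Let $R_j'=\re(z\Sigma_jP)$. We use the cumulant method of Leonov \cite{Leo}. A cumulant of $R'_j$ of given order is a sum of joint cumulants of characters with frequencies $b^{l_1}\xi_1,b^{l_2}\xi_2,\ldots$, where the $\xi$'s lie in a finite set. Such a joint cumulant vanishes if the set of indices $l$ has large diameter. To see this, take a sequence of counterexamples. Along a subsequence, the indices split into an upper group of fixed shape and a lower group at a distance tending to infinity. Eventually every non-zero sum of upper frequencies exceeds, in modulus, all sums of lower ones. Then the mixed moments factorise, and the cumulant is zero.

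Consequently every cumulant of $R'_j$ is $O(j)$. The variance is comparable to $j$, so $R'_j$ is asymptotically normal. Hence $|R_j'|\ge\delta\sqrt j$ outside a set of measure $O(\delta)+o(1)$.

The translations in \eqref{walk} change $R'_j$ by at most a constant depending on $P$. By the $L^2$ ergodic maximal inequality, applied to each of the two flows, the supremum of the averages of $|R_j-R_j'|$ over the rectangles in \eqref{walk} has $L^2$ norm $O(\delta^2\sqrt j)$. Thus, for $\vartheta$ outside a set of measure $O(\delta)+o(1)$, the integral in \eqref{walk} always has modulus at least $\delta\sqrt j\,|\tau s|/2$.

Since $\sqrt j\asymp m^2$ and $\delta$ is arbitrary, there is a set $G_m\subset G$, of measure tending to $1$, on which
\[
|f_{\vartheta+sz}(\tau)-f_\vartheta(\tau)|\ge|\tau|\,(|s|-C\gamma^{j+m})\qquad\text{for all }|s|\le\gamma^j,\ b^{-q}\le|\tau|\le1.
\]
Take $\sigma=sz$ with $s$ uniform on $[0,\gamma^j]$, and let $\Omega=\{S^i(\theta+x)+\sigma\in G_m\}$. Any two values of $s$ that satisfy both $\Omega$ and \eqref{coll} differ by $O(\gamma^j(\gamma^m+\lambda^{m/2}))$. This proves (c).

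\subsection*{Case 3}
Let $d$ be the degree of $b$, and let $\rho\in(\gamma,1)$ be at most the modulus of every conjugate of $b$. Since $1/b$ is integral, for $l\ge0$ the number $b^{-l}$ is an integer combination of $1,\ldots,b^{d-1}$ with coefficients $O(\rho^{-l})$. Therefore
\begin{equation}\label{back}
|g_{-l}|\le C\rho^{-l}\max_{0\le p<d}|g_p|\qquad(g\in G,\ l\ge0).
\end{equation}
As $\rho>\gamma$, it follows that for $\ell\ge d$,
\begin{equation}\label{back2}
\Delta(g)\le C\bigl(\max_{0\le l\le\ell}|g_l|+\lambda^\ell\bigr).
\end{equation}

Let $E=\operatorname{Hom}(M,\R)$. This is a finite-dimensional space, which maps to $G$ by reduction mod $1$. Define $u_l\in\R^k$ and $Su$ as for elements of $G$, and put $\|u\|=\max_{0\le l<d}|u_l|$. The map $S$ is diagonalisable over $\mathbb C$, and its eigenvalues are conjugates of $b$. Write $E=E^-\oplus E^+$, where $E^+$ corresponds to the eigenvalues of modulus greater than $1$.

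Put $\eta=\lambda^m$. If $|g_l|=O(\eta)$ for $0\le l\le\ell$, then there is $u\in E$ whose coordinates $u_0,\ldots,u_\ell$ are the small lifts of $g_0,\ldots,g_\ell$. Indeed, for large $m$ the lifts of $g_0,\ldots,g_{d-1}$ satisfy a fixed generating set of the integer relations in $\Lambda+\cdots+b^{d-1}\Lambda$, and so define $u$. The later lifts satisfy the recurrence given by the minimal polynomial of $b$, because they are small and satisfy it mod $1$.

For integers $i$ and $\ell\ge d$, consider the pseudometric $\max_{i\le l\le i+\ell}|b^l(x-x')\omega|$ on $[0,1]$. Let $\Gamma_{i,\ell}(x)$ be a nearest point to $x$ in a fixed maximal $\eta$-separated set. It has three properties.
\begin{itemize}
\item A ball of radius $4\eta$ contains $O(1)$ values of $\Gamma_{i,\ell}$. This follows by lifting to $E$.
\item There are $b^{O(m+\ell)}$ values in total. Indeed, by the recurrence, $d$ consecutive coordinates known to precision $\eta$ leave $O(1)$ choices for the next one.
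\item $X_i$ and $\Gamma_{i,\ell}$ leave $O(1)$ choices for $X_{i+\ell}$. Indeed, if $|x-x'|\le cb^{-i}$ and the pseudodistance is at most $2\eta$, then induction on $l$ gives $|x-x'|\le b^{-i-\ell}$.
\end{itemize}

Let $T(\ell)$ be the average of $H(\Gamma_{n,\ell}\mid Y_{2m^4}^\theta)$ over $\theta$ and $n\in[m^4,2m^4)$. We have $H(X_{2m^4}\mid X_{m^4},Y_{2m^4})\ge(1-\alpha)m^4-O(1)$. So the chain rule and the properties above give, for $\ell=O(m)$ and large $m$,
\[
(1-\alpha)\ell-O(1)\le T(\ell)\le C(m+\ell).
\]
Given a large constant $L_1$, there are therefore a constant $L_2$ and $\ell\in[L_1m,L_2m]$ such that
\[
T(\ell+q)-T(\ell)\ge(1-\alpha)q/2.
\]
Put $i=n-m$, $Z=(Y_n^\theta,\Gamma_{i,\ell})$ and $A=\Gamma_{i-q,\ell+q}$. Call two values of $A$ neighbours if their pseudodistance is at most $4\eta$. Shifting the range of $n$ by $O(m)$ changes these averages by $o(1)$, and
\[
H(A\mid Z)\ge H(A\mid Y_{2m^4})-H(\Gamma_{i,\ell}\mid Y_{2m^4}).
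\]
Thus (b) holds.

Take $v=b^{-i}t\in\R$ with $t$ uniform on $[0,1]$, and let $\Omega$ be the whole space. Suppose $Z(x)=Z(x')$, and put $\vartheta=S^i(\theta+x)$ and $g=S^i(x'-x)$. Then $|g_l|\le2\eta$ for $0\le l\le\ell$, and
\begin{equation}\label{slide}
f_{\theta+v}(x')-f_{\theta+v}(x)=f_\theta(x')-f_\theta(x)+\lambda^i\bigl(f_{\vartheta+g}(t)-f_\vartheta(t)\bigr).
\end{equation}
So (a) follows from \eqref{lip} and from \eqref{back2} applied to $g$ and $S^mg$.

Suppose in addition that $A(x)$ and $A(x')$ are not neighbours. Then $|g_l|>2\eta$ for some $l\in[-q,0)$, and \eqref{back} gives $\max_{0\le l<d}|g_l|\ge cb^{-q}\eta$. Lift $g$ to $u+u^+$, where $u\in E^-$ and $u^+\in E^+$. We have $|u_l^+|\le C\eta b^{-c(\ell-l)}$ for $0\le l\le\ell$. If $L_1$ is large, then by \eqref{back2},
\[
\Delta(g-u)=O(\lambda^{2m}),\qquad cb^{-q}\eta\le\|u\|\le C\eta.
\]
By \eqref{slide}, the inequality in (c) forces $F(t)=f_{\vartheta+u}(t)-f_\vartheta(t)$ to lie in a fixed interval of length $O(\lambda^{2m})$.

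For $w\in E^-$ define
\[
Q_w(\vartheta,t)=\sum_{l\in\Z}\lambda^l\,w_l\cdot\bigl(\nabla\Phi(\vartheta_l+b^lt\omega)-\nabla\Phi(\vartheta_l)\bigr).
\]
For bounded $t$, the terms are $O(\lambda^l\|w\|)$ when $l\ge0$ and $O((\rho/\gamma)^l\|w\|)$ when $l<0$. The same bounds hold for the terms of $f_{\vartheta+w}-f_\vartheta$. By dominated convergence,
\[
f_{\vartheta+w}(t)-f_\vartheta(t)=Q_w(\vartheta,t)+o(\|w\|)\qquad\text{as }w\to0,
\]
uniformly in $\vartheta$ and bounded $t$. The Fourier coefficient of $Q_w(\cdot,t)$ at $\xi$ is $2\pi\ii\,w(\xi)\,\cc(\xi)(e(\xi t)-1)$. By \eqref{gen}, $Q_w\not\equiv0$ for $w\ne0$.

Apply Lemma~\ref{cocycle} to the family $\{Q_w:\|w\|=1\}$, and use \eqref{scale}. It follows that $F$ has oscillation comparable to $\lambda^p\|S^pu\|$ on every interval of length $b^{-p}$, $p\ge0$. The powers $S^l$, $l\ge0$, are uniformly bounded on $E^-$, so Lemma~\ref{por} applies. Finally,
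\[
\lambda^q\|S^qu\|\ge c(\lambda\rho)^q\|u\|\ge cb^{-2q}\eta\ge c\lambda^{3m/2}.
\]
This is much larger than $\lambda^{2m}$, so (c) follows. The proof of Theorems~A and~B is complete.\qed

\begin{proof}[Proof of the Corollary]
Let $\xi$ be the least positive integer with $\hat\phi(\xi)\ne0$. Then $\cc(\xi)=\sum_{l\ge0}\lambda^{-l}\hat\phi(b^l\xi)$. This is a power series in $1/\lambda$ with non-zero constant term and radius of convergence at least $b^2$. So it has finitely many zeros in $[1,b]$. If no positive power of $b$ is rational, only the constant term is present.
\end{proof}

\section{Proof of Theorem {\rm C}}\label{sec:C}

We construct a function whose values depend on the digits of $x$ only through a few classes of digits. The dimension then drops for the same reason as in the self-affine examples of \cite{Mc,PU}. The difficulty is to obtain such a function from a smooth generator. We do so by prescribing its mixed derivative on a two-dimensional torus.

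Fix $\eps>0$ with $r<2-\alpha-2\eps$. Let $P$ be a large integer, define $b>1$ by $b+1/b=P$, and put $\lambda=b^{-\alpha}$. Let $\mathcal L\subset\R^2$ be the lattice generated by $(1,-1)$ and $(1/b,-b)$. It is preserved by $S(u,s)=(bu,s/b)$, and its dual lattice meets the axes only at $0$. We will take $\phi(x)=\Phi(x,0)$ for a function $\Phi$ on $\R^2/\mathcal L$. Then the group $G$ of Section~\ref{sec:series} is $\R^2/\mathcal L$, with the automorphism $S$.

Put $N=\lfloor P^{1-\eps}\rfloor$, $a_0=\lfloor P/2\rfloor$ and $\mathcal A=\{a_0,\ldots,a_0+N-1\}$. For $a\in\mathcal A$ let
\[
B_a=\frac1N\begin{pmatrix}1&0\\ \epsilon_a&\lambda\end{pmatrix},
\]
where $(\epsilon_{a_0},\epsilon_{a_0+1},\epsilon_{a_0+2})=(1,-2,1)$ and the other $\epsilon_a$ are zero. Set $B_a=0$ for $a\notin\mathcal A$. Then $\sum_aB_a=\operatorname{diag}(1,\lambda)$. Define a column-valued function $U$ and a row-valued function $V=(V_1,V_2)$ by
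\begin{equation}\label{ref}
U(u)=\sum_aB_aU(bu-a),\qquad V(s)=\lambda^{-1}\sum_aV(b(s-a))B_a,
\end{equation}
with $U=0$ for $u\le0$, $U=(1,0)^{\mathsf T}$ for $u\ge1$, $V=0$ for $s\le0$ and $V=(0,1)$ for $s\ge b$.

On continuous functions with these boundary values, the right sides of \eqref{ref} are contractions with ratios at most $3/N$ and $3/(N\lambda)$. Hence $U$ and $V$ exist, and iterating \eqref{ref} shows that they are H\"older with exponents
\[
\alpha_1=\log_b(N/3),\qquad\alpha_2=\alpha_1-\alpha .
\]
For large $P$ we have $\alpha_2>0$ and $\alpha_1+\alpha_2>r$.

The distribution $T_0=\partial_u\partial_s(V(s)U(u))$ is supported in $[a_0/b,(a_0+N)/b]\times[a_0,a_0+N]$, and its total mass is $V(b)U(1)=0$. Let $T$ be the sum of its translates by $\mathcal L$. By \eqref{ref},
\[
T_0(u/b,bs)=b\sum_aV'(bs)B_aU'(u-a).
\]
Replacing $(u,s)$ by $(u+a,s-a)$ in the $a$-th term turns the sum into $\lambda T_0(u,s)$. Thus $T=\lambda\,T\circ S$.

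The mass $T(R)$ of a rectangle $R$ is defined by mixed differences of $V(s)U(u)$ and its translates. It depends continuously on $R$. If $R$ has sides $u$ and $s$, then
\begin{equation}\label{rect}
|T(R)|\le Cu^{\alpha_1}s^{\alpha_2}(1+u+s)^2.
\end{equation}

\begin{lemma}\label{smooth}
There is a real function $\Phi\in C^r(\R^2/\mathcal L)$ such that
\[
f_{\theta+(0,s)}(t)-f_\theta(t)=T\bigl(\theta+[0,t]\times[0,s]\bigr)\qquad\text{for all }\theta\text{ and }s,t\ge0.
\]
\end{lemma}
\begin{proof}
Take a smooth real function $\chi$ with compact support in $(0,\infty)$ and $\sum_l\chi(b^{2l}y)=1$ for $y>0$. For $\zeta\neq0$ in the dual lattice put
\[
\hat\Phi(\zeta)=-\frac{\chi(|\zeta_1/\zeta_2|)}{4\pi^2\zeta_1\zeta_2}\,\hat T(\zeta),
\]
and let $\hat\Phi(0)=0$. The multiplier is smooth away from $0$ and homogeneous of degree $-2$. So the $j$-th Littlewood--Paley piece of $\Phi$ is $T*K(2^j\cdot)$ for a fixed Schwartz function $K$. Integrating by parts once in each variable and using \eqref{rect}, we bound this piece by $C2^{-j(\alpha_1+\alpha_2)}$. Hence $\Phi\in C^r$.

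Since $T=\lambda\,T\circ S$, the distribution $\partial_u\partial_s(\lambda^l\Phi\circ S^l)$ has Fourier coefficients $\chi(b^{-2l}|\zeta_1/\zeta_2|)\hat T(\zeta)$. Their sum over $l$ is $\hat T(\zeta)$. So the two sides of the asserted identity are continuous functions of $\theta$ with the same Fourier coefficients.
\end{proof}

As $T\ne0$, the family $f_\theta$ is not identically zero. By Lemma~\ref{box}, $\dim_B\graph W=D$.

Put $F_s=f_{(0,s)}$. For an integer $a$ we have $(a,s)\equiv(0,s+a)$ modulo $\mathcal L$, so \eqref{scale} gives
\begin{equation}\label{rules}
F_s(a+t)=F_s(a)+F_{s+a}(t),\qquad F_s(t/b)=\lambda F_{s/b}(t).
\end{equation}
A non-zero vector of $\mathcal L$ with first coordinate in $(-1,1)$ has second coordinate of modulus at least $b-2$. Hence no other translate of $T_0$ meets $[0,1]\times[0,b+1]$, and Lemma~\ref{smooth} yields
\begin{equation}\label{shape}
F_s(t)=F_0(t)+V(s)U(t)\qquad(0\le t\le1,\ 0\le s\le b+1).
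\end{equation}

By \eqref{ref}, for integers $i$ and $0\le s\le b+1$,
\begin{equation}\label{V}
V(i+s/b)=V(i)+\lambda^{-1}V(s)B_i,\qquad V(i)=\lambda^{-1}\sum_{a<i}(0,1)B_a .
\end{equation}
In particular, $V_1(a_0+1)=-V_1(a_0+2)=1/(\lambda N)$, and $V_1$ vanishes at all other integers.

Let $t_0=1-1/b$. Then $b=P-1+t_0$, $bt_0=P-2+t_0$ and $U(t_0)=U(1)$. Expanding $F_0(1)=\lambda F_0(b)$ and $F_0(t_0)=\lambda F_0(bt_0)$ by \eqref{rules} and \eqref{shape}, we obtain
\[
\begin{pmatrix}F_0(1)\\F_0(t_0)\end{pmatrix}=\lambda\begin{pmatrix}P-1&1\\P-2&1\end{pmatrix}\begin{pmatrix}F_0(1)\\F_0(t_0)\end{pmatrix}.
\]
The matrix has eigenvalues $b$ and $1/b$, and neither equals $1/\lambda$. Thus $F_0(1)=0$, and so $F_s(1)=V_1(s)$ for $0\le s\le b+1$.

Let $x=\sum_{l\ge1}a_lb^{-l}$, with $a_l\in\{0,\ldots,P-1\}$, be the greedy expansion of $x\in[0,1)$. Put $s_0=0$ and $s_l=a_l+s_{l-1}/b$, so that $s_l\in[0,b+1]$. Iterating \eqref{rules}, we get
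\begin{equation}\label{digits}
f_0(x)=\sum_{l=1}^\infty\lambda^l\sum_{i=0}^{a_l-1}V_1(i+s_{l-1}/b).
\end{equation}

Divide the digits into $N+2$ classes: those below $\mathcal A$, those above $\mathcal A$, and the single elements of $\mathcal A$. By \eqref{V}, the vector $V(s_l)$ is determined by $V(s_{l-1})$ and the class of $a_l$. The same is true of the inner sum in \eqref{digits}, because its terms vanish for $i\notin\mathcal A$. Therefore the classes of $a_1,\ldots,a_J$ determine $f_0(x)$ up to $O(\lambda^J)$.

For $j\ge1$ put $J=\lceil j/\alpha\rceil$. Let $E$ be the set of $x$ such that, for infinitely many $j$, more than $\alpha(J-j)/2$ of the digits $a_{j+1},\ldots,a_J$ lie in $\mathcal A$. If $P$ is large, the number of words $a_1\ldots a_J$ with this property is at most
\[
2^JP^J(N/P)^{\alpha(J-j)/2}\le b^{(1-c)J}.
\]
So $\dim_HE<1$. Since $f_0$ is $\alpha$-H\"older, its graph over $E$ has Hausdorff dimension at most $\dim_HE+1-\alpha<D$.

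The point $(x,f_0(x))$ is determined up to $O(b^{-j})$ by $a_1,\ldots,a_j$ and the classes of $a_{j+1},\ldots,a_J$. For $x\notin E$ and all $j$ large enough, these data belong to a list with at most $P^j(3N^{\alpha/2})^{J-j}$ entries. Hence the graph over the complement of $E$ has Hausdorff dimension at most
\[
\log_bP+\frac{1-\alpha}{\alpha}\log_b\bigl(3P^{\alpha/2}\bigr).
\]
This tends to $1+(1-\alpha)/2<D$ as $P\to\infty$. Since $W-f_0$ is Lipschitz, $\dim_H\graph W<D$ for large $P$.

It remains to produce an entire generator. Take a real even Schwartz function $K$ on $\R$ such that $\hat K$ has compact support in $\R\setminus\{0\}$ and $\sum_l\hat K(b^l\xi)=1$ for $\xi\ne0$. Put
\[
\tilde\Phi(\theta)=\int f_\theta(t)K(t)\,dt,\qquad\tilde\phi(x)=\tilde\Phi(x,0).
\]
The function $\tilde\Phi$ is continuous on the torus, and by \eqref{four} its Fourier coefficients are $\cc(\xi)\hat K(\xi)$. Thus $\tilde\phi$ is almost periodic with bounded spectrum, so it is Lipschitz and extends to an entire function. Moreover,
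\[
\sum_l\lambda^l\cc(b^{-l}\xi)\hat K(b^{-l}\xi)=\cc(\xi),
\]
so $\tilde\phi$ and $\phi$ have the same function $f_0$. The two Weierstrass-type functions therefore differ by a Lipschitz function, and their graphs have the same dimensions. This proves Theorem~C.\qed

\end{document}
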